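\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Fb}{\overline F}
\newcommand{\Lin}{\mathrm{Lin}}
\newcommand{\Arr}{\mathrm{Arr}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\wt}{\widetilde}

\begin{document}
\title{Hyperplane Arrangements and Maximal Pro-$\ell$ Galois Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivic cohomology and linear algebra}

Several conjectures describe the motivic cohomology of a field $F$ using only linear algebra over $F$. Beilinson, Goncharov, MacPherson, Schechtman and Varchenko proposed to build the Hopf algebra of mixed Tate motives from configurations of hyperplanes \cite{BMS}, \cite{BGSV}. Goncharov introduced the polylogarithmic complexes \cite{G1}. He also stated the \emph{universality conjecture}: all mixed Tate motives over $F$ come from iterated integrals on the projective line punctured at rational points (\cite{G2}, Conj.~17).

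Only rational points and rational hyperplanes enter these constructions, so it is not clear why they should detect the finite extensions of $F$. Rudenko \cite{R} overcame this in weight $n$ and degree $n-1$, where he constructed norm maps and proved the strong Suslin reciprocity law. Bolbachan \cite{Bo} then identified the group in this degree with motivic cohomology, in characteristic zero. Kupers, Rudenko and Sierra treated weight three \cite{KRS1} and proved universality for number fields \cite{KRS2}. These results have rational coefficients.

We study the same questions with finite coefficients, in all degrees and over an arbitrary infinite field containing a primitive $\ell$-th root of unity. Unipotent Galois modules take the place of mixed Tate motives, and the maximal pro-$\ell$ Galois group takes the place of the motivic Galois group. We prove universality in this setting for every prime $\ell$. For $\ell=2$ we obtain the full description: the Galois group is exactly the group defined by hyperplane arrangements. This yields complexes built from linear algebra that compute motivic cohomology with coefficients $\Z/2^\nu$ in every degree and weight.

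\subsection{Main definitions and results}

Fix a prime $\ell$. Throughout, $F$ is an infinite field containing a primitive $\ell$-th root of unity. For $\ell=2$ this means any infinite field of characteristic different from $2$. Let $\Fb$ be an algebraic closure, $G_F=\mathrm{Aut}(\Fb/F)$, $F(\ell)$ the maximal pro-$\ell$ Galois extension of $F$, and $G_F(\ell)=\mathrm{Gal}(F(\ell)/F)$.

An \emph{arrangement} over $F$ is a pair $(W,A)$, where $W\neq0$ is a finite-dimensional $F$-vector space and $A$ is a finite set of lines spanning $W$. We regard vectors of $W$ as linear forms on $\PP(W)=\mathrm{Proj}\,\mathrm{Sym}\,W$. Let $X(W,A)\subset\PP(W)$ be the complement of the hyperplanes defined by the lines of $A$. A linear map $W'\to W$ taking each line of $A'$ onto a line of $A$ gives a morphism $X(W,A)\to X(W',A')$. Such morphisms are called \emph{linear}.

An arrangement is \emph{supersolvable} if $\dim W=1$, or if there is a hyperplane $W'\subset W$ with two properties:
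\begin{itemize}
\item the lines of $A$ lying in $W'$ form a supersolvable arrangement $(W',A')$;
\item $(l_1+l_2)\cap W'\in A'$ for any two distinct lines $l_1,l_2\in A\setminus A'$.
\end{itemize}
Every arrangement can be enlarged to a supersolvable one. Denote by $\Arr_F$ the category of complements of supersolvable arrangements and linear morphisms. It contains the point, the moduli spaces $\mathcal M_{0,n}$, and the \emph{punctured lines} $\PP^1\setminus S$, where $S\subset\PP^1(F)$ is finite and $|S|\geq2$.

For $X\in\Arr_F$ let $\Pi(X)$ be the pro-$\ell$ fundamental groupoid of $X_{\Fb}$ with set of objects $X(F)$. If $F\subset\mathbb C$, this is the pro-$\ell$ completion of the groupoid of paths in $X(\mathbb C)$ between $F$-points.

\begin{definition}
The group $\Lin_\ell(F)$ is the automorphism group of the functor $\Pi$ on $\Arr_F$. Its elements are the families of continuous automorphisms of the groupoids $\Pi(X)$ that fix all objects and commute with all linear morphisms.
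\end{definition}

This is a profinite group, and its definition refers only to points and hyperplanes defined over $F$. The Galois action on paths gives a homomorphism
\[
\rho\colon G_F(\ell)\lra\Lin_\ell(F).
\]
Injectivity of $\rho$ is the counterpart of the universality conjecture. Surjectivity says that all relations between $\ell$-adic iterated integrals come from linear morphisms.

\begin{theorem}\label{main}
\begin{itemize}
\item[(a)] For every $\ell$ the map $\rho$ is split injective. More precisely,
\[
\Lin_\ell(F)=\Lin_\ell(F(\ell))\rtimes G_F(\ell).
\]
\item[(b)] For every infinite field of characteristic different from $2$, the map
\[
\rho\colon G_F(2)\lra\Lin_2(F)
\]
is an isomorphism.
\end{itemize}
\end{theorem}

The group $\Lin_2(F)$ acts on the pro-$2$ fundamental group $T$ of $\Gm$. Consider the canonically truncated complex of continuous cochains
\[
\mathcal C_\nu(F,n)=\tau_{\leq n}\,C^\bullet\bigl(\Lin_2(F),\,T^{\otimes n}/2^\nu\bigr).
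\]

\begin{corollary}\label{C1}
For all $i$, all $n\geq0$ and all $\nu\geq1$,
\[
H^i\mathcal C_\nu(F,n)\cong H^i_{\mathcal M}(F,\Z/2^\nu(n)).
\]
In particular these groups have norm maps for all finite extensions, and for $n\geq1$ there are exact sequences
\[
0\lra H^i\mathcal C_\nu(F,n)\lra H^i\mathcal C_\nu(F(t),n)\lra\bigoplus_{x\in\mathbb A^1_F}H^{i-1}\mathcal C_\nu(F(x),n-1)\lra0,
\]
where $x$ runs over the closed points.
\end{corollary}

For $i=n-1$ this sequence is the analogue of the main theorem of \cite{R}. The next two corollaries hold for every $\ell$.

For a punctured line $U$ and $a\in U(F)$ put $V_n(U,a)=\Z_\ell[[\pi(U,a)]]/I^n$. Here $\pi$ is the geometric pro-$\ell$ fundamental group and $I$ is the augmentation ideal. This Galois module is an iterated extension of Tate modules $\Z_\ell(j)$. Following Wojtkowiak \cite{W}, we call its matrix coefficients \emph{$\ell$-adic iterated integrals}.

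\begin{corollary}[Universality]\label{C2}
\begin{itemize}
\item[(a)] The outer actions of $G_F(\ell)$ on the groups $\pi(U)$, for all punctured lines $U$ over $F$, are jointly faithful.
\item[(b)] Every locally constant function $G_F(\ell)\to\FF_\ell$ is a polynomial in $\ell$-adic iterated integrals reduced modulo $\ell$. Every finite discrete $\FF_\ell[G_F(\ell)]$-module is a subquotient of a direct sum of tensor products of the modules $V_n(U,a)$.
\item[(c)] If $F$ contains all $\ell$-power roots of unity, then $G_F(\ell)$ embeds in a product of groups of unitriangular matrices over $\Z_\ell$. In particular it is residually torsion-free nilpotent.
\end{itemize}
\end{corollary}

Part (a) has an elementary form. Consider two operations on finite subsets $S\subset\PP^1(\Fb)$ containing $0,1,\infty$:
\begin{itemize}
\item[(i)] apply a fractional linear map taking three points of $S$ to $0,1,\infty$;
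\item[(ii)] replace $S$ by $\{z : z^\ell\in S\}$.
\end{itemize}

\begin{corollary}\label{C3}
The field $F(\ell)$ is generated by the elements other than $\infty$ of the sets obtained from subsets of $\PP^1(F)$ by iterating (i) and (ii).
\end{corollary}

\begin{remark}
These operations are due to Anderson and Ihara \cite{AI}, who used them to describe the field cut out by the Galois action on the fundamental group of one punctured line over a number field. Corollary \ref{C2}(a) is a pro-$\ell$ analogue, over an arbitrary base, of the faithfulness theorem of Belyi \cite{Be}.

Describing a Galois group by automorphisms of fundamental groups is the aim of Grothendieck--Teichm\"uller theory \cite{D}. The closest results we know are those of Pop \cite{P} on the Ihara/Oda--Matsumoto conjecture and of Pop and Topaz \cite{PT}, who use line arrangements. They concern absolute Galois groups and rest on birational anabelian geometry, which we do not use.
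\end{remark}

\begin{remark}
For odd $\ell$ we do not prove that $\rho$ is surjective. Theorem \ref{main}(a) reduces this question to fields with $F=F(\ell)$. We also make no claim about the conjectures with rational coefficients.
\end{remark}

\subsection{The structure of the article}

The proof starts from the following observation. Let $L=F(\alpha)$ with $\alpha^\ell\in F$, and regard $L$ as an $F$-vector space. Remove all rational hyperplanes from $\PP(L)$. Multiplication by $\alpha$ is a linear automorphism of order $\ell$ of the complement, and its fixed locus is $\mathrm{Spec}\,L$. By Smith theory this fixed locus can be read off from the pro-$\ell$ fundamental group. In this way linear algebra over $F$ determines linear algebra over $L$. The idea of recovering paths to fixed points from torsion elements was used for $\mathcal M_{0,4}$ and $\mathcal M_{0,5}$ by Lochak and Schneps \cite{LS}.

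Section \ref{S2} proves the classical facts that we need. Section \ref{S3} reduces Theorem \ref{main} to Lemmas \ref{L1} and \ref{L2}. Section \ref{S4} describes how elements of $\Lin_\ell(F)$ act on universal coverings. The two lemmas are proved in Sections \ref{S5} and \ref{S6}, and the corollaries in Section \ref{S7}. The norm residue theorem is used only for Corollary \ref{C1}.

\subsection{Notations and conventions}\label{conv}

From now on we write $\Lin$ for $\Lin_\ell$. Fundamental groups, coverings and cohomology of schemes are taken after base change to $\Fb$. We write $H^*(Z)$ for \'etale cohomology with coefficients $\FF_\ell$, and call $Z$ \emph{acyclic} if $H^*(Z)=H^0(Z)=\FF_\ell$.

For connected $Z$ let $\wt Z$ be a universal pro-$\ell$ covering, with deck group $\pi(Z)$. A \emph{path} from an $\Fb$-point $a$ to an $\Fb$-point $b$ is a $\pi(Z)$-orbit $[\tilde a,\tilde b]$ of pairs of points of $\wt Z$ lying over $a$ and $b$. The groupoid of paths between the points of a set $S$ is denoted by $\Pi(Z;S)$.

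We use the following standard facts.
\begin{itemize}
\item The map $H^i(\pi(Z),\FF_\ell)\to H^i(Z)$ is bijective for $i\leq1$ and injective for $i=2$. If it is bijective for all $i$, then $\wt Z$ is acyclic, by d\'evissage on the coefficients.
\item A homomorphism of pro-$\ell$ groups is onto if it is injective on $H^1$.
\item A pro-$\ell$ group with $H^2=0$ is free.
\end{itemize}

\section{Classical results on arrangements and coverings}\label{S2}

\subsection{Supersolvable arrangements}

The first lemma is the pro-$\ell$ form of well-known properties of fiber-type arrangements \cite{FR}.

\begin{lemma}\label{arr}
Let $X=X(W,A)\in\Arr_F$.
\begin{itemize}
\item[(a)] The covering $\wt X$ is acyclic.
\item[(b)] There are finitely many linear morphisms $X\to X_j$, with each $X_j\in\Arr_F$ defined over the prime field, such that $\pi(X)\to\prod_j\pi(X_j)$ is injective.
\item[(c)] The groupoid $\Pi(X)$ is generated by the images of the groupoids $\Pi(U)$ under linear morphisms from punctured lines.
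\end{itemize}
\end{lemma}

\begin{proof}
We prove (a) and (b) by induction on $\dim W$, the case of a point being trivial. Let $W'$ and $A'$ be as in the definition and put $X'=X(W',A')$. Choose a functional $\lambda$ on $W$ with kernel $W'$. Let $w_1,\dots,w_m$ span the lines of $A\setminus A'$, with $\lambda(w_i)=1$, and let $w_0$ span a line of $A'$. The function $w_1/w_0$ identifies $X$ with the complement in $X'\times\mathbb A^1$ of the graphs of the functions $(w_1-w_i)/w_0$. These graphs are disjoint, because $w_i-w_j$ spans a line of $A'$ for $1\leq i<j\leq m$.

Put $Z=X\times_{X'}\wt X'$ and let $U$ be a fiber of $Z\to\wt X'$. Since $\wt X'$ is acyclic, the Gysin sequence shows that $H^*(Z)\to H^*(U)$ is bijective. Hence $Z$ is connected, $\pi(Z)$ is free, $\pi(U)\to\pi(Z)$ is an isomorphism, and $H^*(\pi(Z),\FF_\ell)=H^*(Z)$. So $\wt X=\wt Z$ is acyclic, and the sequence
\begin{equation}\label{fib}
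1\lra\pi(U)\lra\pi(X)\lra\pi(X')\lra1
\end{equation}
is exact.

Let $N_m$ be the complement of the arrangement in $F^{m+1}$ formed by the basis vectors $e_0,\dots,e_m$ and the differences $e_i-e_j$ for $1\leq i<j\leq m$. It is supersolvable: the hyperplane spanned by $e_0$ and the differences carries the arrangement defining $N_{m-1}$. The map $e_i\mapsto w_i$ gives a linear morphism $X\to N_m$. It takes the fibers of $X\to X'$ isomorphically to the fibers of $N_m\to N_{m-1}$. By (\ref{fib}) for $N_m$, it is injective on $\pi(U)$. Together with the morphisms obtained from $X'$, this proves (b).

By Kummer theory, $H^1(X)$ has a basis consisting of the classes of $w/w_0$, where $w$ runs over generators of the lines of $A$ other than $Fw_0$. A general $F$-line through a point $a\in X(F)$ meets the hyperplanes in distinct points. So $H^1(X)$ injects into $H^1$ of this punctured line, and the loops on the line generate $\pi(X,a)$. Any two rational points lie on an $F$-line. This proves (c).
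\end{proof}

We also need infinite sets $A$. Such a set is called supersolvable if it is a directed union of finite supersolvable arrangements $A_i$ in $W$. We then put $Y=X(W,A)=\varprojlim X(W,A_i)$. The covering $\wt Y$ and the groupoids $\Pi(Y;S)$ are the corresponding inverse limits. In particular $\wt Y$ is acyclic. Linear morphisms are defined as before.

\begin{lemma}\label{semi}
Let $W_1,\dots,W_k$ be proper subspaces of $W$. The set $A$ of all lines contained in none of them is supersolvable.
\end{lemma}

\begin{proof}
We use induction on $\dim W$ and may assume $\dim W\geq2$. Let $A_0\subset A$ be finite and nonempty. For distinct $l_1,l_2\in A_0$ the space $(l_1+l_2)\cap W_i$ has dimension at most one. As $F$ is infinite, there is a hyperplane $W'$, different from every $W_i$, that contains none of these finitely many lines and no line of $A_0$. The lines $(l_1+l_2)\cap W'$ then belong to $A$. By induction they lie in a finite supersolvable arrangement $A'\subset A$ in $W'$. The arrangement $A_0\cup A'$ is supersolvable.
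\end{proof}

\subsection{Smith theory}

The next lemma is P.~A.~Smith's theorem on fixed points of acyclic spaces, applied to a universal covering.

\begin{lemma}\label{smith}
Let $Y$ be the complement of a finite or infinite supersolvable arrangement. Let $\theta$ be an automorphism of $Y$ of order $\ell$, not necessarily linear.
\begin{itemize}
\item[(a)] Each $\Fb$-point of $\wt Y$ lying over $Y^\theta$ is fixed by a unique lift of $\theta$ to $\wt Y$. This lift has order $\ell$.
\item[(b)] If $t$ is a lift of order $\ell$, then $\wt Y^t$ is a universal pro-$\ell$ covering of one connected component of $Y^\theta$.
\item[(c)] Let $S$ be a set of $\Fb$-points of a component $C$ of $Y^\theta$. Then $\Pi(C;S)\to\Pi(Y;S)$ is injective, and its image consists of the paths fixed by $\theta$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) holds because $\pi(Y)$ acts simply transitively on the lifts and on each fiber.

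For (b) put $\Gamma=\langle t\rangle$ and $d=\dim Y$. The coordinate ring of $\wt Y$ is a domain of transcendence degree $d$ over $\Fb$. It is a union of $\Gamma$-stable finitely generated subalgebras. So $\wt Y$ is an inverse limit of affine $\Gamma$-varieties $V$ of dimension at most $d$. The action on $V\setminus V^\Gamma$ is free, hence the relative equivariant cohomology
\[
H^i_\Gamma(V,V^\Gamma)=H^i(V/\Gamma,V^\Gamma)
\]
vanishes for $i>2d$. Passing to the limit and using that $\wt Y$ is acyclic, we get for all large $i$
\[
\FF_\ell=H^i_\Gamma(\wt Y)\cong H^i_\Gamma(\wt Y^t)\cong\bigoplus_{j\leq i}H^j(\wt Y^t).
\]
Thus $\wt Y^t$ is nonempty and acyclic.

Let $Y'\to Y$ be a finite intermediate covering on which $t$ acts. Its fixed locus is open and closed in the preimage of $Y^\theta$, so it is finite \'etale over $Y^\theta$. Being connected, $\wt Y^t$ is therefore a profinite \'etale covering of a single component. Two of its points in the same fiber differ by a deck transformation commuting with $t$. So this covering is Galois with a pro-$\ell$ group. It is universal because $H^1(\wt Y^t)=0$.

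For (c) choose $\tilde a$ over $a\in S$, and let $t$ be the lift fixing $\tilde a$. A path $[\tilde a,\tilde b]$ is fixed by $\theta$ exactly when $\tilde b\in\wt Y^t$. Now apply (b).
\end{proof}

\subsection{Kummer towers}

Let $U$ be a punctured line over $\Fb$. An \emph{elementary covering} of $U$ is the map $z\mapsto z^\ell$ onto $U$, in a coordinate in which $0$ and $\infty$ are punctures. Its source is again a punctured line. A \emph{Kummer tower} is a composition of elementary coverings. The following fact goes back to \cite{AI}.

\begin{lemma}\label{tower}
Every $\gamma\neq1$ in $\pi(U,b)$ acts nontrivially on the fiber over $b$ of some Kummer tower.
\end{lemma}

\begin{proof}
Let $I$ be the augmentation ideal of $\FF_\ell[[\pi(U,b)]]$, and let $d$ be the largest integer with $\gamma-1\in I^d$. We use induction on $d$. Since $\pi(U,b)$ is free, $\gamma-1$ defines a nonzero element
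\[
\xi\in I^d/I^{d+1}=H_1(U,\FF_\ell)^{\otimes d}.
\]
The characters $\chi$ of the elementary coverings span $H^1(U)$. So for one of them $\xi\notin(\ker\chi)^{\otimes d}$. Let $U'\to U$ be the corresponding covering. If $\chi(\gamma)\neq0$, we are done; this includes the case $d=1$. Otherwise $\gamma$ lies in the subgroup $\pi(U',b')$. The image of $H_1(U',\FF_\ell)$ lies in $\ker\chi$, so the integer attached to $\gamma$ in this subgroup is smaller than $d$.
\end{proof}

\section{The plan of the proof of Theorem \ref{main}}\label{S3}

\subsection{Galois action and restriction}

The group $G_F$ acts on each $\Pi(X)$, compatibly with linear morphisms. It acts trivially on $H^1(X)$, which is spanned by Kummer classes of functions defined over $F$. The automorphisms of a finitely generated pro-$\ell$ group that are trivial on $H^1$ form a pro-$\ell$ group. Hence $G_F$ acts on $\pi(X,a)$, and on each torsor of paths, through a pro-$\ell$ quotient. This defines $\rho$. We use the same letter for the map $G_F\to\Lin(F)$.

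For $F\subset L\subset\Fb$ there is a \emph{restriction} homomorphism $\Lin(L)\to\Lin(F)$. It keeps only the arrangements and base points defined over $F$. It is compatible with $\rho$ and the inclusion $G_L\subset G_F$.

\subsection{Two key lemmas}

\begin{lemma}\label{L1}
Let $L/F$ be a cyclic extension of degree $\ell$. Then the restriction $\Lin(L)\to\Lin(F)$ is injective, and $\rho$ induces a bijection of coset spaces
\[
G_F/G_L\lra\Lin(F)/\Lin(L).
\]
\end{lemma}

In particular the norm map for $L/F$ on the cohomology of $\Lin$ is a corestriction from a subgroup of index $\ell$.

\begin{lemma}\label{L2}
If $\ell=2$ and $F=F(2)$, then $\Lin(F)=1$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}]
Every finite subextension $L$ of $F(\ell)/F$ is a tower of cyclic extensions of degree $\ell$. So the conclusion of Lemma \ref{L1} holds for all such $L$, and we regard $\Lin(L)$ as a subgroup of $\Lin(F)$. Any finite collection of arrangements, points and linear morphisms over $F(\ell)$ is defined over some $L$. Therefore
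\[
\Lin(F(\ell))=\varprojlim_L\Lin(L)=\bigcap_L\Lin(L).
\]

Let $\sigma\in\Lin(F)$. For each $L$, the elements $g\in G_F(\ell)$ with $\rho(g)^{-1}\sigma\in\Lin(L)$ form one coset of $\mathrm{Gal}(F(\ell)/L)$. These cosets decrease as $L$ grows, so they have exactly one common element. Thus $\sigma=\rho(g)\tau$ for unique $g\in G_F(\ell)$ and $\tau\in\Lin(F(\ell))$.

Since $F(\ell)/F$ is Galois, $g\in G_F$ acts on $\Lin(F(\ell))$ by transport of structure. After restriction to $F$ this action is conjugation by $\rho(g)$. So $\Lin(F(\ell))$ is normal, which proves (a). Part (b) follows from (a) and Lemma \ref{L2} applied to the field $F(2)$.
\end{proof}

\section{The group $\Lin(F)$ and universal coverings}\label{S4}

\subsection{Lifts}

Let $X\in\Arr_F$ and $\sigma\in\Lin(F)$. A \emph{lift} of $\sigma$ to $\wt X$ is a permutation $s$ of the set of points of $\wt X$ over $X(F)$ that preserves each fiber and satisfies
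\[
\sigma[\tilde a,\tilde b]=[s\tilde a,s\tilde b]\quad\text{for all }\tilde a,\tilde b.
\]
A lift is determined by its value at one point. This value can be any point of the same fiber, because $\sigma$ respects composition of paths. The lifts of the identity are the deck transformations. So the pairs $(\sigma,s)$ form a group $E(\wt X)$, with an exact sequence
\begin{equation}\label{ext}
1\lra\pi(X)\lra E(\wt X)\lra\Lin(F)\lra1.
\end{equation}
We usually write $s$ for $(\sigma,s)$.

Let $\tilde f\colon\wt X\to\wt X'$ cover a linear morphism $f$. There is a unique lift $\tilde f_*s$ of $\sigma$ to $\wt X'$ with
\begin{equation}\label{push}
(\tilde f_*s)\circ\tilde f=\tilde f\circ s.
\end{equation}
Indeed, we may impose this equality at one point, and it then holds at all points because $\sigma$ commutes with $f$. The map $\tilde f_*$ is a homomorphism of the extensions (\ref{ext}), and it is functorial in $\tilde f$. For a deck transformation $p$, the map $p_*$ is conjugation by $p$.

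For an infinite supersolvable arrangement with complement $Y=\varprojlim X_i$, put $E(\wt Y)=\varprojlim E(\wt X_i)$. This makes sense even when $Y$ has no rational points. The lifts of a given $\sigma$ to the $\wt X_i$ form an inverse system of torsors under profinite groups, so its limit is nonempty. Hence (\ref{ext}) is exact for $Y$. The maps $\tilde f_*$ extend to this setting.

\subsection{Outer automorphisms determine paths}

\begin{lemma}\label{inner}
Let $\sigma\in\Lin(F)$. Suppose that for every punctured line $U$ with at least three punctures, some lift of $\sigma$ to $\wt U$ commutes with $\pi(U)$. Then $\sigma=1$.
\end{lemma}

\begin{proof}
The group $\pi(U)$ is free of rank at least two, so its center is trivial and such a lift $s_U$ is unique. Suppose that $\tilde f\colon\wt U_1\to\wt U$ covers an open immersion of punctured lines. Then $\pi(U_1)\to\pi(U)$ is onto, so $\tilde f_*s_{U_1}=s_U$.

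We claim that $s_U$ fixes each point $\tilde a$ over a point $a\in U(F)$. Choose $\theta\in\mathrm{PGL}_2(F)$ of order $\ell$ fixing $a$. By the previous paragraph and (\ref{push}), we may replace $U$ by $\bigcap_i\theta^iU$. Let $t$ be the lift of $\theta$ fixing $\tilde a$. Then $t_*s_U=s_U$, so $t$ also fixes $s_U\tilde a$. The locus $U^\theta$ is finite, so by Lemma \ref{smith}(b) the lift $t$ has only one fixed point. This proves the claim.

Thus $\sigma$ is the identity on $\Pi(U)$. The same holds for a line with two punctures, since each of its paths comes from a line with three. Now apply Lemma \ref{arr}(c).
\end{proof}

\section{Proof of Lemma \ref{L1}}\label{S5}

Write $L=F(\alpha)\subset\Fb$ with $\alpha^\ell\in F$.

\subsection{The field extension as a fixed locus}

Regard $L$ as an $F$-vector space, and let $B$ be the complement of all $F$-rational hyperplanes in $\PP(L)$. This arrangement is supersolvable by Lemma \ref{semi}. An $\Fb$-point of $B$ is an injective $F$-linear map $L\to\Fb$, up to a scalar.

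The group $L^\times$ acts on $B$ by linear automorphisms. Multiplication by $\alpha$ gives an automorphism $\theta$ of order $\ell$. Its eigenvalues are distinct, and its fixed points are the $\ell$ field embeddings:
\[
B^\theta(\Fb)=\mathrm{Hom}_{F\text{-alg}}(L,\Fb)=G_F/G_L.
\]
Let $x_0\in B(L)$ be the given embedding.

Let $\mathcal T$ be the set of lifts of $\theta$ to $\wt B$ that have order $\ell$. By Lemma \ref{smith}, each of them has exactly one fixed point, and this identifies $\mathcal T$ with the preimage of $B^\theta(\Fb)$ in $\wt B$. Conjugation by $\pi(B)$ corresponds to the action by deck transformations.

For $s\in E(\wt B)$ and $t\in\mathcal T$, the element $p=s\,(t_*s)^{-1}$ lies in $\pi(B)$. Put ${}^st=pt$. This is again a lift of $\theta$, and the product
\[
(pt)^\ell=p\cdot t_*(p)\cdots t_*^{\ell-1}(p)=s\,(t_*^\ell s)^{-1}
\]
equals $1$. So ${}^st\in\mathcal T$. For another element $s'$ we have
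\[
{}^{s'}(pt)=s'\,p\,(t_*s')^{-1}p^{-1}\cdot pt=s's\,\bigl(t_*(s's)\bigr)^{-1}\,t={}^{s's}t.
\]
We have thus defined an action of $E(\wt B)$ on $\mathcal T$. It extends conjugation by $\pi(B)$. Passing to quotients, we get an action of $\Lin(F)$ on $B^\theta(\Fb)$.

Let $g\in G_F$, and let $\tilde g$ be a $g$-semilinear automorphism of $\wt B$ over $B$. It defines an element $s\in E(\wt B)$ over $\rho(g)$. The element $t_*s$ is defined by $t\tilde gt^{-1}$, so ${}^st=\tilde gt\tilde g^{-1}$. Hence $\rho(g)$ acts on $B^\theta(\Fb)$ as $g$ does.

Denote by $\Lin(F)_0$ the stabilizer of $x_0$. We have shown that
\[
G_F/G_L\lra\Lin(F)/\Lin(F)_0
\]
is bijective. It remains to prove that restriction maps $\Lin(L)$ bijectively onto $\Lin(F)_0$.

Fix $\tilde x_0$ over $x_0$, and from now on let $t$ be the lift of $\theta$ fixing it. The group $\pi(B)$ acts simply transitively on the fiber over $x_0$. This gives the following criterion.

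\begin{lemma}\label{crit}
An element $\sigma\in\Lin(F)$ lies in $\Lin(F)_0$ if and only if it has a lift $s_B\in E(\wt B)$ with $t_*s_B=s_B$. This lift is unique. \qed
\end{lemma}

\subsection{Extension to points over $L$}\label{points}

Let $\sigma\in\Lin(F)_0$ and $X=X(W,A)\in\Arr_F$. A point $x\in X(L)$ is given by an $F$-linear map $\varphi\colon W\to L$ that is nonzero on every line of $A$. It determines $\varphi$ up to $L^\times$. The map $\varphi$ defines a linear morphism $f\colon B\to X$ with $f(x_0)=x$. For $\tilde x$ over $x$, let $\tilde f\colon\wt B\to\wt X$ be the map covering $f$ with $\tilde f(\tilde x_0)=\tilde x$. Put
\[
s_{\tilde x}=\tilde f_*s_B\in E(\wt X).
\]

This does not depend on $\varphi$. Indeed, the automorphism of $B$ given by $c\in L^\times$ commutes with $\theta$ and fixes $x_0$. Its lift $\tilde c$ fixing $\tilde x_0$ commutes with $t$. So $\tilde c_*s_B=s_B$ by the uniqueness in Lemma \ref{crit}.

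The definition gives $s_{\tilde h(\tilde x)}=\tilde h_*s_{\tilde x}$ whenever $\tilde h$ covers a linear morphism over $F$. In particular $s_{p\tilde x}=p\,s_{\tilde x}\,p^{-1}$ for $p\in\pi(X)$.

Now let $s$ be any lift of $\sigma$ to $\wt X$. Then $s\,s_{\tilde x}^{-1}$ is a deck transformation, and we set
\begin{equation}\label{extend}
s\tilde x=(s\,s_{\tilde x}^{-1})\,\tilde x.
\end{equation}
If $x\in X(F)$, then $f$ factors through a point and $s_{\tilde x}$ is the lift fixing $\tilde x$. So (\ref{extend}) agrees with the given action of $s$ over $X(F)$. The identities above imply
\[
s(p\tilde x)=(sps^{-1})(s\tilde x),\qquad (ps)\tilde x=p(s\tilde x),\qquad \tilde h(s\tilde x)=(\tilde h_*s)(\tilde h\tilde x).
\]
Therefore the rule $\sigma[\tilde x,\tilde y]=[s\tilde x,s\tilde y]$ is well defined and independent of $s$. It extends $\sigma$ to a continuous automorphism of $\Pi(X;X(L))$ for every $X\in\Arr_F$. These automorphisms commute with linear morphisms defined over $F$.

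\subsection{Extension to arrangements over $L$}

Let $Z=X(W,A)\in\Arr_L$, and let $S\subset Z(L)$ be finite and nonempty. Let $W^\circ\subset W$ be the set of forms that vanish at no point of $S$. It is the complement of finitely many $L$-hyperplanes. Define two schemes:
\begin{itemize}
\item $C$, over $L$, is the complement of the arrangement of all $L$-lines spanned by vectors of $W^\circ$;
\item $Y$, over $F$, is the complement of the arrangement of all $F$-lines spanned by vectors of $W^\circ$, where $W$ is now regarded as an $F$-vector space.
\end{itemize}
The second arrangement is supersolvable by Lemma \ref{semi}.

Multiplication by $\alpha$ gives a linear automorphism $\theta$ of $Y$ of order $\ell$. Its fixed locus in $\PP(W\otimes_F\Fb)$ is the disjoint union of the spaces $\PP(W\otimes_{L,\iota}\Fb)$ over the embeddings $\iota\colon L\to\Fb$. The component of $Y^\theta$ belonging to the given embedding is $C_{\Fb}$. In particular $S$ is a set of $L$-points of $Y$.

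By Section \ref{points}, $\sigma$ acts on $\Pi(Y;S)$ and commutes with $\theta$. By Lemma \ref{smith}(c), it therefore preserves the subgroupoid $\Pi(C;S)$.

Let $X\in\Arr_F$ and let $h\colon Z\to X_L$ be a linear morphism over $L$. It is given by an $F$-linear map from the space of forms of $X$ to $W$, which sends the defining forms of $X$ into $W^\circ$. The same map defines a linear morphism $Y\to X$ over $F$, whose restriction to $C$ agrees with $h$. So the composite
\[
\Pi(C;S)\lra\Pi(Z;S)\stackrel{h_*}{\lra}\Pi(X;X(L))
\]
commutes with $\sigma$. The first arrow is onto, because $C$ is a limit of dense open subsets of the smooth variety $Z$. The maps $h_*$ are jointly injective on each set of paths, by Lemma \ref{arr}(b) over $L$. Hence $\sigma$ and $\sigma^{-1}$ descend to $\Pi(Z;S)$.

The resulting automorphism is the only one that fixes the objects and commutes with all the maps $h_*$. So these automorphisms agree as $S$ varies, and they define an automorphism $\sigma_L$ of $\Pi(Z)$. If $k\colon Z\to Z'$ is linear over $L$, then so is $h'k$ for every linear $h'\colon Z'\to X_L$. Joint injectivity of the maps $h'_*$ shows that $\sigma_L$ commutes with $k$. Thus $\sigma_L\in\Lin(L)$. Taking $Z=X_L$ and $h=\mathrm{id}$ shows that $\sigma_L$ restricts to $\sigma$.

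\subsection{Uniqueness}

Let $\tau\in\Lin(L)$ restrict to $\sigma\in\Lin(F)$. For $X\in\Arr_F$, restriction identifies the lifts of $\tau$ to $\wt X$ with those of $\sigma$, compatibly with the maps $\tilde f_*$. The same holds for $\wt B$.

Since $x_0$ is an $L$-point, $\tau$ has a unique lift to $\wt B$ fixing $\tilde x_0$. This lift is invariant under $t_*$, because $t$ fixes $\tilde x_0$. By Lemma \ref{crit}, $\sigma\in\Lin(F)_0$ and the lift is $s_B$. Consequently $s_{\tilde x}$ is the lift of $\tau$ fixing $\tilde x$, and every lift of $\tau$ satisfies (\ref{extend}).

So $\tau$ and $\sigma_L$ agree on $\Pi(X;X(L))$ for all $X\in\Arr_F$. By Lemma \ref{arr}(b) they are equal. This completes the proof of Lemma \ref{L1}. \qed

\section{Proof of Lemma \ref{L2}}\label{S6}

In this section $\ell=2$, every element of $F$ is a square, and $\sigma\in\Lin(F)$. The field $F$ contains infinitely many roots of unity, so it is not finitely generated.

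\subsection{The duplication relation}

Although $z\mapsto z^2$ is not linear, we show that $\sigma$ commutes with it at general points. To do so we realize a conic as the fixed curve of a Cremona involution.

\begin{lemma}\label{dup}
Let $q\colon U'\to U$ be an elementary covering of punctured lines over $F$. There is a finitely generated subfield $F_0\subset F$ such that $q_*$ commutes with $\sigma$ on all paths between points of $U'(F)$ that are not defined over $F_0$.
\end{lemma}

\begin{proof}
Fractional linear maps are linear morphisms. So we may assume that $q(z)=z^2$, $U=\Gm\setminus D$ and $U'=\Gm\setminus D'$ with $D'=q^{-1}(D)$. Let $\Lambda\subset F^\times$ be the subgroup generated by $D'$.

Consider the arrangement in $F^3$ formed by the basis vectors $u_0,u_1,u_2$ and all $u_i-cu_j$ with $i\neq j$ and $c\in\Lambda$. It is supersolvable, as one sees by taking $W'=\langle u_0,u_1\rangle$. In the coordinates $x=u_1/u_0$ and $y=u_2/u_1$ its complement is
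\[
Y=\{(x,y)\in\Gm^2 : x,\ y,\ xy\notin\Lambda\}.
\]
It carries the involution $\theta(x,y)=(y,x)$, which is not linear.

We claim that $\sigma$ commutes with $\theta$ on $\Pi(Y;Y(F))$. For $e\in F^\times\setminus\Lambda$ put $U_e=\Gm\setminus(\Lambda\cup e^{-1}\Lambda)$. The horizontal and vertical maps $U_e\to Y$,
\[
z\longmapsto(z,e)=(1:z:ez),\qquad z\longmapsto(e,z)=(1:e:ez),
\]
are linear, and $\theta$ exchanges them. So $\sigma\theta=\theta\sigma$ on all horizontal and vertical paths. It is enough to show that these paths generate the groupoid topologically.

Two rational points $(x_0,y_0)$ and $(x_1,y_1)$ are joined by such paths through $(x',y_0)$ and $(x',y_1)$. Here we take $x'$ outside the group generated by $\Lambda$, $y_0$ and $y_1$.

Next, $H^1(Y)$ has a basis formed by the Kummer classes of $x$, $y$, $x-c$, $y-c$ and $xy-c$, for $c\in\Lambda$. On the horizontal line through $(x_0,y_0)$, the classes of $x$, $x-c$ and $xy-c$ remain independent and the others vanish. The others remain independent on the vertical line. So the loops on these two lines generate $\pi(Y,(x_0,y_0))$ topologically. This proves the claim.

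The fixed locus of $\theta$ is the connected curve $C=\{(z,z) : z^2\notin\Lambda\}$. By Lemma \ref{smith}(c), $\sigma$ preserves the subgroupoid $\Pi(C;C(F))$. The functions $x$ and $xy$ define linear morphisms $Y\to U'$ and $Y\to U$. They commute with $\sigma$, and on $C$ they satisfy $xy=q\circ x$. Moreover $x$ identifies $C$ with a limit of open subsets of $U'$. So every path in $U'$ between points of $x(C(F))$ comes from $C$, and $q_*$ commutes with $\sigma$ on such paths.

The square roots of the elements of $\Lambda$ form a finitely generated group. Take for $F_0$ the field that it generates.
\end{proof}

\subsection{End of the proof}

Let $U$ be a punctured line over $F$ with at least three punctures. Every Kummer tower over $U$ can be defined over $F$. All its punctures, and all its points over $U(F)$, are then rational.

Take finitely many Kummer towers, and let $N\subset\pi(U)$ be the open normal subgroup acting trivially on their fibers. Choose a finitely generated field $F_0\subset F$ over which all their elementary steps are defined and which satisfies Lemma \ref{dup} for each step. Choose $b\in U(F)$ not defined over $F_0$. Then no point over $b$, at any stage of any of the towers, is defined over $F_0$.

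Let $\gamma\in\pi(U,b)$. Lift it to a path $\gamma'$ in one of the towers, from $b'$ to $b''$. By Lemma \ref{dup}, the path $\sigma(\gamma')$ lifts $\sigma(\gamma)$, and it has the same endpoints as $\gamma'$. So $\gamma$ and $\sigma(\gamma)$ act in the same way on the fibers. Hence a lift $s$ of $\sigma$ fixing a point of $\wt U$ over $b$ satisfies
\[
sps^{-1}\equiv p\pmod N\qquad\text{for all }p\in\pi(U).
\]

The lifts with this property form a nonempty closed subset of the compact set of all lifts of $\sigma$. These subsets decrease as the collection of towers grows, so some lift belongs to all of them. By Lemma \ref{tower} the subgroups $N$ have trivial intersection. This lift therefore commutes with $\pi(U)$, and Lemma \ref{inner} gives $\sigma=1$. \qed

\begin{remark}
The hypothesis $\ell=2$ is needed only in Lemma \ref{dup}. To extend Theorem \ref{main}(b) to odd $\ell$, it would suffice to prove that lemma for $z\mapsto z^\ell$ over fields with $F=F(\ell)$.
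\end{remark}

\section{Proofs of the corollaries}\label{S7}

\begin{proof}[Proof of Corollary \ref{C1}]
We use two theorems of Voevodsky \cite{V}, valid for every field $K$ of characteristic different from $2$. First, $K^M_*(K)/2\cong H^*(K,\Z/2)$. Second,
\[
H^i_{\mathcal M}(K,\Z/2^\nu(n))\cong H^i(K,\mu_{2^\nu}^{\otimes n})\qquad\text{for }i\leq n.
\]
The left side vanishes for $i>n$.

The first theorem gives $H^i(F(2),\Z/2)=0$ for $i>0$. By the Hochschild--Serre spectral sequence, $G_F(2)$ and $G_F$ have the same cohomology with coefficients in $\mu_{2^\nu}^{\otimes n}=T^{\otimes n}/2^\nu$. Now apply Theorem \ref{main}(b) and the second theorem. The norm maps and the exact sequence are those of motivic cohomology; the sequence comes from localization and homotopy invariance.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C2}]
If $g$ acts by an inner automorphism on every $\pi(U)$, then $\rho(g)=1$ by Lemma \ref{inner}. So $g=1$ by Theorem \ref{main}(a). This proves (a).

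The group $\pi(U,a)$ embeds in $\varprojlim_n V_n(U,a)/\ell$. By (a), the matrix coefficients of the modules $V_n(U,a)/\ell$ separate the points of $G_F(\ell)$. An algebra of locally constant $\FF_\ell$-valued functions that separates the points of a profinite set contains all such functions. A finite module embeds in a direct sum of copies of this algebra, and products of matrix coefficients are matrix coefficients of tensor products. This proves (b).

Under the hypothesis of (c), the Galois group acts trivially on the graded pieces $H_1(U,\Z_\ell)^{\otimes j}$ of $V_n(U,a)$. So these jointly faithful representations are unitriangular.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C3}]
Let $F'$ be the field generated by the elements in question. Clearly $F\subset F'\subset F(\ell)$. Let $U$ be a punctured line over $F$ with at least three punctures, and let $b\in U(F)$. We may assume that $0,1,\infty$ are punctures.

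Apply operations (i) and (ii) to the set consisting of the punctures and $b$. This shows that every Kummer tower over $U$ has a model over $F'$ in which all points over $b$ are rational. Hence for $g\in G_{F'}$ and $\gamma\in\pi(U,b)$, the loops $\gamma$ and $g(\gamma)$ act in the same way on the fibers of all towers. By Lemma \ref{tower} they are equal. Then $\rho(g)=1$ by Lemma \ref{inner}, and $g$ fixes $F(\ell)$ by Theorem \ref{main}(a). So $F'=F(\ell)$.
\end{proof}

\end{document}
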